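\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,vmargin={3.2cm,3.2cm},hmargin={2.5cm,2.5cm}]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\nb}{\overline{\mathbf{n}}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Mb}{\overline{\mathbf{M}}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Sk}{\mathsf{Sk}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vol}{\mathrm{vol}}
\def\d{{\rm d}}
\def\e{{\rm e}}

\title{\textsc{Brownian surfaces from growth-fragmentations}}
\author{Claude}
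\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct the Brownian sphere, the Brownian disk and the closed orientable Brownian surfaces of every genus, as metric measure spaces, from a growth-fragmentation and independent uniform variables. The cells give the perimeters of the cycles at each height, and the uniform variables tell where these cycles pinch. In genus $g$ the growth-fragmentation undergoes exactly $g$ mergers, two cells of sizes $x$ and $y$ merging with a weight proportional to $(xy)^{7/2}(x+y)^{-5/2}$. The planar case carries out a programme of Bertoin, Curien and Kortchemski. The general case gives a rigorous form to Ishibashi and Kawai's picture of random surfaces as splitting and joining strings. The proof cuts the labelled graph that codes a Brownian surface along a maximal spanning forest.
\end{abstract}

\section{Introduction}

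Brownian surfaces are the random compact metric spaces that describe large uniform maps of a given topology. The sphere was treated by Le Gall \cite{LG13} and Miermont \cite{Mie13}, and the other orientable surfaces by Bettinelli and Miermont \cite{BM17,BM22}. All are defined as quotients of labelled trees or graphs. The peeling process suggests another picture, in which one sweeps the surface by balls of growing radius and watches the cycles that bound them. Bertoin, Curien and Kortchemski \cite{BCK} proved that, in a Boltzmann triangulation of a large polygon, the lengths of these cycles converge to an explicit growth-fragmentation. Their stated motivation was the converse problem: to build the Brownian sphere or disk from this process and from independent uniform variables that locate the splittings.

We give such a construction, and we show that one additional rule, by which two cycles may merge, produces the Brownian surfaces of all genera.

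We first recall the growth-fragmentation. Set $c=\sqrt{3/(2\pi)}$, $w(x)=c\,x^{-5/2}$ and
\[
\Psi(q)=-\frac83\,q+\int_0^{1/2}\big((1-y)^q-1+qy\big)\,\big(y(1-y)\big)^{-5/2}\,\d y .
\]
Let $X$ be the positive self-similar Markov process whose generator sends $x^q$ to $c\Psi(q)x^{q-1/2}$. This is the process of \cite{BCK}, run at speed $c$. It gives the size of a \emph{cell}, and we call its time parameter the \emph{height}. Each jump $-y$ of a cell is a \emph{split}, at which a daughter of size $y$ is born. Daughters evolve independently according to the same rules. We write $\P_x$ for the law of the tree of cells started from size $x$. A \emph{point} of the tree is a cell together with a height at which it is alive, and a \emph{leaf} is an infinite line of descent. The sum of the squared sizes at birth in generation $n$ converges to a variable $A$, the \emph{area}. Applying this to the descent of each cell defines a measure $\A$ on leaves, of total mass $A$.

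To start from size $0$, let $Z$ be the continuous-state branching process (CSBP) with mechanism $\sqrt{8/3}\,\lambda^{3/2}$, whose L\'evy measure is $w(y)\d y$. Normalize its excursion measure so that
\begin{equation}\label{eq:u}
1-\e^{-\lambda Z_t}\quad\text{has integral}\quad \big(\lambda^{-1/2}+t\sqrt{2/3}\big)^{-2}.
\end{equation}
Take for the ancestor cell a time-reversed excursion of $Z$, born at height $0$, and let all other cells evolve as $X$. This gives a $\sigma$-finite measure $\n^\bullet$ on trees of cells. We set $\n_0=A^{-1}\cdot\n^\bullet$.

\paragraph{Main result.} The construction has three steps.

\smallskip\noindent\emph{Mergers.} Set
\begin{equation}\label{eq:K}
K(x,y)=4xy\,\frac{w(x+y)}{w(x)w(y)}=\frac4c\,\frac{(xy)^{7/2}}{(x+y)^{5/2}} .
\end{equation}
We define $\n_{g+1}$ from $\n_g$ as follows. Choose a height $r$ above all previous mergers, and an unordered pair of distinct cells alive at $r$, with weight $K(x,y)\,\d r$, where $x$ and $y$ are their sizes. Stop both cells at $r$ and erase what they would have produced afterwards. Replace them by an independent tree of law $\P_{x+y}$ started at height $r$. We call a configuration under $\n_g$ a \emph{diagram}. It carries the area measure $\A$ of the leaves that were not erased, and $A$ again denotes its total mass. Splits and mergers are called \emph{nodes}, and $h(v)$ is the height of the node $v$.

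\smallskip\noindent\emph{Gluing.} Give the nodes independent uniform variables $U_v,V_v$ on $[0,1]$. Think of a cell, at each height, as a circle parametrized by $[0,1]$. Every node emits two \emph{corners}, which travel down the diagram by the following rules, where $\{\cdot\}$ is the fractional part.
\begin{itemize}
\item[(S)] At a split, let $\delta$ be the fraction of the size taken by the daughter. A corner at position $u$ on the mother moves to
\[
b_{\delta,U}(u)=(1-\delta)u+\delta\one_{u>U}.
\]
A corner at position $u$ on the daughter moves to position $(1-\delta)U+\delta\{u-V\}$ on the mother. The two new corners start at $(1-\delta)U$ and $(1-\delta)U+\delta$.
\item[(M)] At a merger of cells of sizes $x<y$, let $\delta=x/(x+y)$. A corner at position $u$ moves to $\{u-V\}/\delta$ on the smaller cell if $\{u-V\}<\delta$, and to $(\{u-V\}-\delta)/(1-\delta)$ on the larger cell otherwise. One new corner starts at position $0$ of each of these cells.
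\end{itemize}
All corners reach the ancestor cell, where they are cyclically ordered. As splits are dense, we first apply the rules at finitely many nodes only. Corollary \ref{cor:order} shows that the order of any finite set of corners converges in probability as the remaining nodes are added.

\smallskip\noindent\emph{Distances.} Give each corner the height of its node. For two corners $\alpha,\beta$, set
\begin{equation}\label{eq:D0}
D^\circ(\alpha,\beta)=h(\alpha)+h(\beta)-2\max\Big(\inf_{[\alpha,\beta]}h,\ \inf_{[\beta,\alpha]}h\Big),
\end{equation}
the intervals being those of the cyclic order. Let $D$ be the largest pseudo-distance on nodes such that $D(v,v')\le D^\circ(\alpha,\alpha')$ whenever $\alpha$ is a corner of $v$ and $\alpha'$ is a corner of $v'$. Let $(\mathbf S,D)$ be the associated complete metric space. If the nodes met along the way to a leaf converge in $\mathbf S$, we send the leaf to their limit. Let $\mathrm{Vol}$ be the image of $\A$ by this map.

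Recall that the number of rooted maps of genus $g$ with $n$ edges is equivalent to $t_g\,n^{5(g-1)/2}12^n$, for a constant $t_g>0$.

\begin{theorem}\label{thm:main}
Let $g\ge0$. We have
\begin{equation}\label{eq:arealaw}
\n_g(A\in\d a)=3^{-g}\,t_g\,(2a)^{5(g-1)/2}\,\d a .
\end{equation}
Under $\n_g$, the limit above exists for $\A$-almost every leaf, and conditionally on $A=a$, the space $(\mathbf S,a^{-1/4}D,a^{-1}\mathrm{Vol})$ is the Brownian surface of genus $g$ with unit area.
\end{theorem}

Since $|h(v)-h(v')|\le D(v,v')\le h(v)+h(v')$, the height is the distance to a point of $\mathbf S$. The next result says that the cells are indeed the cycles seen from this point. Let $\M_g$ be the measure on pointed Brownian surfaces of genus $g$ whose area is distributed as in \eqref{eq:arealaw}. It is defined in Section \ref{sec:surfaces}, along with the cycles at heights and their perimeters.

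\begin{theorem}\label{thm:slice}
Let $g\ge0$. Under $\M_g$, the cycles at heights, with their perimeters, their genealogy and the volume measure, are distributed as the diagram under $\n_g$. In particular, for all $r_1,\dots,r_n>0$, the ranked perimeters at these heights have the same joint law as the ranked sizes of the cells.
\end{theorem}

As is usual for measured trees, equality in law refers to the finite graphs spanned by sampled points; see Section \ref{sec:proofslice}. The disk, which is the setting of \cite{BCK}, is obtained in the same way.

\begin{corollary}\label{cor:disk}
Perform the construction under $\P_x$, setting $D^\circ(\alpha,\beta)=\infty$ when the maximum in \eqref{eq:D0} is $0$. Then $(\mathbf S,D,\mathrm{Vol})$ is the free Brownian disk with perimeter $x$.
\end{corollary}

Several earlier works are close to the planar case. Theorem \ref{thm:slice} for $g=0$ is due to Le Gall and Riera \cite{LGR20}, and the area measure comes from \cite{BBCK}. In their characterization of the Brownian sphere, Miller and Sheffield \cite{MS} describe the exploration towards a target by a L\'evy net, in which disks are attached at uniform positions. This is the mechanism of rule (S) along one branch. The maps $b_{\delta,U}$ are the elementary bridges of Bertoin and Le Gall \cite{BLG}. Kammerer \cite{Kam} uses a similar flow, driven by a growth-fragmentation and uniform variables, to describe first-passage geodesics and to define candidate limits of maps with high degrees. He suggests that it should also describe the geodesics of the Brownian disk. The bibliography of \cite{MR} lists a work entitled \emph{L\'evy snakes, self-similar Markov trees and applications to the reconstruction of random geometries}, which we have not seen and which may overlap with our planar case.

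For $g\ge1$ we know of no earlier rigorous description of the cycles at heights. The idea comes from physics. Building on \cite{KKMW}, Ishibashi and Kawai \cite{IK} proposed that two-dimensional quantum gravity in all genera is generated by strings that split and join, with the geodesic distance as time. Their cubic interaction appears here as the weight $2xy(x+y)$ in \eqref{eq:Theta}, which is the same for splits and mergers.

\paragraph{Maximal spanning forests.} A Brownian surface is coded by a graph with one face and Brownian labels. We mark Poisson points on it and cut every loop, and every path between two marks, at its lowest label. When there are enough marks, what remains is a family of independent Brownian snakes, and the cuts are distributed according to their exit measures (Proposition \ref{prop:forest}). Read from the top down, the cycles below the marks are then independent CSBPs, reconnected at uniform points. A time reversal shows that the marked part of the diagram under $\n_g$ has the same law. It remains to see that the unmarked splits hardly affect the cyclic order. For this we use an estimate of Yamada--Watanabe type.

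\medskip
Section \ref{sec:gf} studies the measures $\n_g$, and Section \ref{sec:glue} constructs the cyclic order. Section \ref{sec:slicing} contains the decomposition of Brownian surfaces. The theorems are proved in Section \ref{sec:proofs}.

\section{Growth-fragmentations with mergers}\label{sec:gf}

Our aim in this section is to find the law of the part of a diagram that lies below a Poisson sample of leaves. We write $\nb_g$ and $\nb^\bullet$ for the measures obtained from $\n_g$ and $\n^\bullet$ by shifting all heights by a Lebesgue-distributed amount. We do not distinguish between the left- and right-continuous versions of a path.

\subsection{The area}

The cumulant function of the growth-fragmentation vanishes at $2$ and is negative at $5/2$ \cite[Section 4.1]{BCK}. By \cite{Ber}, the sum of the squared sizes at birth in generation $n$ is therefore a martingale, and the sum over all cells of the sizes at birth to the power $5/2$ has finite mean. The following law is known (compare \cite{BBCK}), but it has a short proof.

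\begin{lemma}\label{lem:area}
We have $\E_x[\e^{-\mu A}]=\varphi_\mu(x)$, where $\varphi_\mu(x)=(1+x\sqrt{2\mu})\,\e^{-x\sqrt{2\mu}}$.
\end{lemma}

\begin{proof}
Write $\varphi=\varphi_\mu$. One checks that $\varphi((1-y)x)\varphi(yx)-\varphi(x)=-y(1-y)\,x\varphi'(x)$. Hence the drift of $\varphi(X_t)\prod_{s\le t}\varphi(|\Delta X_s|)$ is a multiple of
\[
-\frac83+\int_0^{1/2}y^2\big(y(1-y)\big)^{-5/2}\d y=-\frac83+\int_0^1t^{-1/2}(1+t)\,\d t=0,
\]
where $y=t/(1+t)$. This bounded process is thus a martingale. Since $X$ tends to $0$, iteration shows that $\varphi(x)$ is the expected product of $\varphi$ over the sizes at birth in generation $n$. The largest of these sizes tends to $0$ as $n\to\infty$, and $-\log\varphi(y)\sim\mu y^2$ as $y\to0$. The claim follows.
\end{proof}

In particular $0<A<\infty$ and $\E_x[A]=x^2$. By Fatou's lemma and equality of the means, the area of a cell is the sum of those of its daughters, so $\A$ is well defined. Also $\E_x[A^{5/4}]$ is a finite multiple of $x^{5/2}$. The largest area in generation $n$ therefore tends to $0$, and $\A$ has no atoms.

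\subsection{The branching process and its reversal}

We index CSBPs by height and run them \emph{downwards}. Let $Q^{t,y}$ be the law of $Z$ started from $y>0$ at height $t$ and stopped at $0$. Let $Q^{a,0}$ be the excursion measure started at height $a$. The function of $\lambda$ in \eqref{eq:u} preserves the upper half-plane, so it is a complete Bernstein function. Hence the marginals of $Z$ have densities on $(0,\infty)$. Integrating \eqref{eq:u} over time gives
\begin{equation}\label{eq:entrance}
\int_t^\infty\d a\ Q^{a,0}(Z_t\in\d y)=\tfrac12\,y\,w(y)\,\d y,\qquad y>0 .
\end{equation}
We define finite measures on paths, for $s<t$ and $x,y>0$, by
\begin{gather*}
Q^{t,y}\big(Z|_{[s,t]}\in\cdot\,,\,Z_s\in\d x\big)=y\,\sE_{s,x}^{t,y}\,\d x,\qquad\qquad Q^{t,y}=y\,\sR^{t,y},\\
\int_s^\infty\d a\ Q^{a,0}\big(Z|_{[s,a]}\in\cdot\,,\,Z_s\in\d x\big)=\sT_{s,x}\,\d x .
\end{gather*}
Identities involving them are meant for almost all values of the parameters. This is enough, since the parameters will always be integrated against densities.

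Let $S$ be the centred stable process with L\'evy measure $w(y)\d y$ on $(0,\infty)$. The process $Z$ is obtained from $S$ by the time change $\d t=\d u/S_u$. Let $Y$ be obtained by the same time change from the dual process, which has negative jumps, killed when it leaves $(0,\infty)$. Write $\widehat Q_{s,x}$ for the law of $Y$ started from $x$ at height $s$ and run \emph{upwards}. Then
\begin{equation}\label{eq:dual}
\widehat Q_{s,x}\big(Y|_{[s,t]}\in\cdot\,,\,Y_t\in\d y\big)=x\,\sE_{s,x}^{t,y}\,\d y .
\end{equation}
Indeed, consider positive paths of $S$ with Lebesgue-distributed starting point and duration $u$. Time reversal sends this measure to its analogue for the dual process. Multiplying by the symmetric factor $1/(S_0S_u)$ and changing time gives \eqref{eq:dual}.

For a jump of $Z$ of size $\Delta$, we write $\delta$ for $\Delta$ divided by the larger of the two values of $Z$ at the jump. The next lemma is a form of the classical link between CSBPs and Fleming--Viot processes \cite{Bir,DL}.

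\begin{lemma}\label{lem:ratio}
Let $Z'$ and $Z''$ be independent CSBPs started from $uy$ and $(1-u)y$ at height $t$. Set $Z=Z'+Z''$ and $F=Z'/Z$. On the event $\{Z_s>0\}$,
\[
\E[F_s\mid Z]=u,\qquad \E\big[(F_s-u)^2\mid Z\big]\le\sum\delta^2,
\]
where the sum is over the jumps of $Z$ in $[s,t]$.
\end{lemma}

\begin{proof}
Change time so that $Z$ becomes a stopped stable process. Jumps then occur at rate $w(\Delta)\d\Delta$, and each belongs to $Z'$ with probability $F_-$, the value of $F$ just before it. Attach to each jump a variable $U$, uniform on $[0,F_-]$ if the jump belongs to $Z'$ and uniform on $[F_-,1]$ otherwise. Until absorption, the triples (time, $\Delta$, $U$) have a deterministic product compensator, so they form a stopped Poisson process. The process $Z$ is a function of the first two coordinates. Hence the variable $U$ of a jump is uniform, and independent of $Z$ and of all that precedes the jump.

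By It\^o's formula, $F$ is a purely discontinuous martingale until absorption, with jumps $\delta(\one_{U\le F_-}-F_-)$. The sum of the jumps with $\Delta>\varepsilon$ needs no compensation, so it converges in probability to $F-u$ as $\varepsilon\to0$, locally uniformly. Given $Z$, its terms are centred, orthogonal and bounded by $\delta$.
\end{proof}

\subsection{Many-to-one formulas}

The \emph{lineage} of a point or leaf of a tree is the path of sizes that leads to it. At each jump of the lineage there is a \emph{side tree}, stemming from the piece which the lineage does not follow. We say that a lineage is \emph{decorated} if, given this path, the side trees are independent, with law $\P_\Delta$ at a jump of size $\Delta$. If the lineage ends at a point of size $y$, we also require that the tree above this point be independent, with law $\P_y$. In these statements we do not record which piece of a split is called the mother.

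\begin{lemma}\label{lem:mto}
The following operations produce decorated lineages, distributed as indicated.
\begin{enumerate}
\item[(i)] Under $\P_x$ started at height $s$, sum over the points at height $t$: \ $\frac{x}{w(x)}\int w(y)\,\d y\ \sE_{s,x}^{t,y}$.
\item[(ii)] Under $\P_x$ started at height $s$, integrate a leaf against $\A$: \ $\frac{2x}{w(x)}\,\sT_{s,x}$.
\item[(iii)] Under $\nb_0$, sum over the points at height $t$: \ $\frac12\int w(y)\,\d y\ \sR^{t,y}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Kill $Y$ when it first loses more than half of its value in a jump. The result is self-similar, and its generator sends $x^q$ to $c\Phi(q)x^{q-1/2}$, where
\[
\Phi(q)=\int_0^\infty\big((1-y)^q\one_{y<1/2}-1+qy\big)\,y^{-5/2}\,\d y .
\]
This is the finite part of $\int_0^{1/2}(1-y)^qy^{-5/2}\d y$. The substitution $y=t/(1+t)$ gives $\Phi(-5/2)=0=\Psi(0)$ and $\Phi(-3/2)=-8/3=\Psi(1)$. The functions $\Phi(\cdot-5/2)$ and $\Psi$ also have the same second derivative, so they are equal. By Lamperti's representation and an Esscher transform, $X$ is the Doob transform of the killed process by $w$.

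Next, a cell of size $z$ bears a daughter of size $y<z/2$ at rate
\begin{equation}\label{eq:split}
z\,\frac{w(y)\,w(z-y)}{w(z)}\,\d y .
\end{equation}
This is $w(y)/w(z)$ times the rate at which $Y$ jumps from $z$ to $y$. The mother then goes on as a tree of law $\P_{z-y}$. By the compensation formula and induction on $n$, the sum over the points of generation $n$ gives a decorated lineage distributed as $\frac{w(Y_t)}{w(x)}\cdot\widehat Q_{s,x}$, restricted to paths with exactly $n$ jumps by more than half. Sum over $n$ and use \eqref{eq:dual}.

(ii) By (i) and $\E_y[A]=y^2$, the leaves higher than $t$ have decorated lineages on $[s,t]$, distributed as $\frac{x}{w(x)}\int y^2w(y)\d y\,\sE_{s,x}^{t,y}$. By \eqref{eq:entrance} and the Markov property, the corresponding restriction of $\sT_{s,x}$ is $\frac12\int y^2w(y)\d y\,\sE_{s,x}^{t,y}$. Now let $t$ range over a dense set.

(iii) View the end of the ancestor cell under $\nb^\bullet$ as a leaf $\ell$. By \eqref{eq:entrance}, the Markov property and (ii), the restriction of $\nb^\bullet$ to the event that the ancestor is alive at $t$ is
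\begin{equation}\label{eq:spine}
\tfrac12\int w(y)\,\d y\ \sR^{t,y}\otimes\P_y(\d T)\,\A_T(\d\ell).
\end{equation}
Here the lineage below $t$ carries its side trees, and $T$ is the tree above it. Integrate a second leaf $\ell'$ against $\A$. By \eqref{eq:spine}, the resulting measure is symmetric in $(\ell,\ell')$ on the event that the two lineages share their point at height $t$. Countably many such events cover the whole space, so the measure is symmetric. Dividing by $A$, we get $\nb^\bullet=\nb_0\otimes\A(\d\ell)$. Insert this in \eqref{eq:spine} and divide by the area of $T$.
\end{proof}

The compensation formula also handles a sum over the splits and over the two orderings of their pieces. One sums over points, integrates over their height, and divides a point of size $z$ with the weight \eqref{eq:split}, where now $0<y<z$. The two trees above the split are independent, with laws $\P_y$ and $\P_{z-y}$.

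\subsection{Skeletons}\label{sec:skeletons}

A \emph{shape} of type $(g,k)$ is a connected graph, oriented upwards without directed cycles, whose vertices are:
\begin{itemize}
\item a root at the bottom and $k\ge1$ numbered tips at the top, all of degree $1$;
\item $k+g-1$ splits, with one lower edge and two upper edges;
\item $g$ mergers, with one upper edge and an ordered pair of lower edges.
\end{itemize}
It has $m=2g+k-1$ nodes. It has no nontrivial automorphism, since each edge can be reached by going down from a tip. An edge between two nodes is called \emph{inner}.

A \emph{skeleton} is a shape with heights at its vertices and a path of sizes along each edge. At a node $v$, the three sizes are $x_v$, $y_v$ and $x_v+y_v$. At a merger, the first lower edge has the smaller size $x_v$. Define a $\sigma$-finite measure on skeletons by
\begin{equation}\label{eq:Theta}
\Theta_{g,k}=\sum_{\text{shapes}}\int\prod_{\text{nodes }v}2\,x_vy_v(x_v+y_v)\,\d x_v\,\d y_v\,\d h(v)\quad\sR\otimes\bigotimes_{\text{inner edges}}\sE\ \otimes\bigotimes_{\text{tip edges}}\sT .
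\end{equation}
The parameters of each factor are the heights and sizes at the nodes that end the edge. Heights increase along edges, and $x_v<y_v$ at mergers. When there is no node, we set $\Theta_{0,1}=\int\d a\,Q^{a,0}$.

Given a diagram, consider a Poisson process of pairs (leaf, date) with intensity $\A\otimes\mathrm{Leb}_{\R_+}$. For an integer $\mu\ge1$, the \emph{$\mu$-marks} are the leaves with date at most $\mu$, numbered by date. Say that $\mu$ is \emph{good} if there is a $\mu$-mark and every merger lies below a $\mu$-mark. In that case the points lying below $\mu$-marks form a skeleton $\Sk_\mu$, in which we also record the dates. Otherwise we set $\Sk_\mu=\dagger$.

Every point has positive area above it. Hence all large $\mu$ are good, and every node of the diagram is a node of $\Sk_\mu$ for $\mu$ large.

\begin{proposition}\label{prop:gfskel}
Under $\nb_g$, on the event that $\mu$ is good, $\Sk_\mu$ is distributed as
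\begin{equation}\label{eq:sklaw}
\sum_{k\ge1}\frac{\mu^k}{k!}\ \prod\varphi_\mu(\Delta)\cdot\Theta_{g,k},
\end{equation}
where the product is over the sizes $\Delta$ of the jumps inside the edges. The dates are independent uniform order statistics.
\end{proposition}

\begin{proof}
Integrate $k$ leaves against $\A^{\otimes k}$ and fix a shape. The case with no node is the identity $\nb^\bullet=\nb_0\otimes\A$, so assume $m\ge1$. The measure $\nb_g$ is built from a tree of law $\nb_0$ and one further tree above each merger, by summing over the $2g$ points that merge and integrating over the heights of the mergers. What lay above these points is erased, and integrates to $1$. Cutting the skeleton at its mergers leaves $g+1$ finite binary trees, whose ends are marks or merging points. We compute their law from the bottom up, using Lemma \ref{lem:mto} for each edge and \eqref{eq:split} for each split.

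Let us gather the factors at a node with sizes $x$, $y$ and $z=x+y$. At a split they are
\[
w(z)\,\d z\cdot z\frac{w(x)w(y)}{w(z)}\,\d x\,\d h\cdot\frac{x}{w(x)}\frac{y}{w(y)}=xyz\,\d x\,\d y\,\d h .
\]
At a merger they are
\[
w(x)\,\d x\ w(y)\,\d y\cdot K(x,y)\,\d h\cdot\frac z{w(z)}=4xyz\,\d x\,\d y\,\d h .
\]
There remain a factor $1/2$ for the root edge and a factor $2$ for each tip. Since $2^{k-1}4^g=2^m$, the skeleton is distributed as $\Theta_{g,k}$, and all its edges are decorated.

Poisson sampling adds the weight $\mu^k\e^{-\mu A}/k!$. As $\A$ has no atoms, $A$ is the sum of the areas of the side trees. We conclude with Lemma \ref{lem:area}.
\end{proof}

\section{Gluing the cycles}\label{sec:glue}

We now show that rules (S) and (M) define a cyclic order, and that this order is stable under small perturbations.

\subsection{Finitely many nodes}

A \emph{pattern} is a shape, with a choice of a mother among the upper edges of each split, and a number $\delta_v\in(0,1)$ at each node. Given the variables $U_v,V_v$, the rules carry the corners down to the root edge, positions being constant along edges.

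On each edge we keep an ordered list of corners, with nondecreasing positions. At a node, the new lists are obtained by cutting the old ones at $U_v$, $V_v$ or $\{V_v+\delta_v\}$ and concatenating the pieces with the new corners. These cuts almost surely miss all positions. The cyclic order therefore remains well defined if we insert along the edges independent nondecreasing maps of $[0,1]$, even if they are not injective.

\begin{lemma}\label{lem:mother}
The law of the cyclic order of a pattern does not change if, at a split, we exchange mother and daughter and replace $\delta$ by $1-\delta$.
\end{lemma}

Here the two corners of a split are told apart by the upper edge whose circle follows them.

\begin{proof}
View each inner edge as a circle. Its upper node puts a corner on it; if there are two, fix one. Its lower node puts the point $U$ or $V$ on it. Call \emph{twist} the difference of these two positions modulo $1$. The cyclic order is a function of the twists, and this function does not involve the choice of mothers, which only fixes the origins of the circles. Each twist is a uniform variable of the lower node, used for no other edge there, minus a function of the variables of the upper node. So the twists are independent and uniform, whatever the mothers.
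\end{proof}

\subsection{A stability estimate}

Consider finitely many independent random nondecreasing maps of $[0,1]$, of two kinds. A \emph{main} map is of the form $b_{\delta,U}$, with $\delta$ fixed and $U$ uniform. A \emph{perturbation} is a map $B$ such that $\E[B(u)]=u$ and $\E[(B(u)-u)^2]\le\eta_B$ for all $u$. We assume that
\begin{equation}\label{eq:budget}
\sum_{\text{main maps}}\delta^2\le H,\qquad\sum_{\text{perturbations}}\eta_B\le\eta .
\end{equation}
The next proof adapts the argument of Yamada and Watanabe, which is used for related flows in \cite{DL}.

\begin{lemma}\label{lem:YW}
Let $F'$ be the image of $u'$ under all the maps, applied in a fixed order, and let $F$ be the image of $u$ under the main maps only. Then
\[
\E|F'-F|\le|u'-u|+\frac{H+2}{\log(1+1/\eta)} .
\]
\end{lemma}

\begin{proof}
Set $\epsilon=1/\log(1+1/\eta)$. Let $f$ be the even function with $f(0)=f'(0)=0$ and $f''(x)=\epsilon/(|x|+\eta)$. For $0<x\le1$ we have $0\le1-f'(x)\le\epsilon\log(1/x)$. Hence $|x|-\epsilon\le f(x)\le|x|$ on $[-1,1]$.

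We follow the expectation of $f$ at the difference of the two positions. A perturbation $B$ increases it by at most $\epsilon\eta_B/(2\eta)$. A main map turns a gap $d>0$ into $d+\xi\ge0$, where $\E[\xi]=0$ and $\E[\xi^2]\le\delta^2d$. Since $d+t\xi\ge(1-t)d$ for $t\in[0,1]$,
\[
f(d+\xi)-f(d)-f'(d)\xi=\xi^2\int_0^1(1-t)f''(d+t\xi)\,\d t\le\epsilon\,\xi^2/d .
\]
So a main map increases the expectation by at most $\epsilon\delta^2$. It leaves a zero gap unchanged. Summing these bounds gives the result.
\end{proof}

\begin{proposition}\label{prop:stable}
Fix a pattern and $H<\infty$. Insert main maps and perturbations along its inner edges, satisfying \eqref{eq:budget} and independent of the variables at the nodes. The probability that deleting the perturbations changes the cyclic order tends to $0$ as $\eta\to0$, uniformly in the inserted maps.
\end{proposition}

\begin{proof}
Run the two systems side by side and let $\eta\to0$. We claim that, at both ends of each edge, the lists agree with probability tending to $1$, and the differences of positions tend to $0$ in probability. We argue from the top down. The property passes along an edge by Lemma \ref{lem:YW}, applied conditionally on the positions at its upper end. At a node $v$, each cut is uniform and independent of the incoming positions. It thus separates the two positions of a corner with probability tending to $0$. If no cut does so, the new lists agree, and differences are multiplied by at most $\max(1/\delta_v,1/(1-\delta_v))$.
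\end{proof}

Now fix a diagram. Call a finite set $I$ of nodes \emph{closed} if it contains all mergers and, with each of its nodes, the birth nodes of the cells just below that node (the ancestor has none). Every finite set of nodes lies in a closed one. The part of the diagram below a nonempty closed set $I$ is a pattern with node set $I$, once we add a tip edge for each missing upper edge. Corners of $I$ enter all other splits through the mother. For a finite set $J\supset I$, let $O_I^J$ be the cyclic order of the corners of $I$ obtained by applying the rules at the nodes of $J$ only.

\begin{corollary}\label{cor:order}
Given the diagram, $O_I^J$ converges in probability as $J$ increases to the set of all nodes. The limit does not depend on the exhaustion, and the limits define a cyclic order on all corners.
\end{corollary}

\begin{proof}
Sizes are bounded away from $0$ on the inner edges of the pattern of $I$, so the sum $H$ of $\delta^2$ over their splits is finite. For $J\subset J'$, view the splits of $J\setminus I$ on these edges as main maps, and those of $J'\setminus J$ as perturbations with $\eta_B=\delta^2$. Proposition \ref{prop:stable} shows that $(O_I^J)_J$ is Cauchy in probability. Finally, $O_{I'}^J$ extends $O_I^J$ when $I\subset I'$.
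\end{proof}

\section{Slicing Brownian surfaces at heights}\label{sec:slicing}

In this section we define skeletons for Brownian surfaces, and compute their law together with the contour order.

\subsection{The Brownian snake}

Let $\N_a$ be the excursion measure of the Brownian snake started from $a$. It describes a Brownian tree, with a contour of duration $\sigma$ and Brownian labels equal to $a$ at the root. We use the usual normalization $\N_a(1-\e^{-\mu\sigma})=\sqrt{\mu/2}$. We say that a labelled segment $(\gamma_t)$ is \emph{dressed} if snakes are grafted on its two sides according to independent Poisson processes with intensity $2\,\d t\,\N_{\gamma_t}$. We need four known facts.

\begin{itemize}
\item[(F1)] \emph{Exit measures} \cite{LG99,CLG,LG19}. For $r<a$, the exit local time $L^r$ is a diffuse measure on the contour. It is carried by the times at which the label path from the root first hits $r$ at its endpoint. For fixed $r$, almost everywhere, $L^r$ is the weak limit of $\varepsilon^{-2}$ times Lebesgue measure on the times at which this path stays above $r$ and ends below $r+\varepsilon$. The total masses $(Z_r)_{r<a}$ are distributed as $Q^{a,0}$, and $Z$ dies at the minimal label.
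\item[(F2)] \emph{Special Markov property} \cite{LG18}. Condition on the snake truncated at the first visits to $r$. The subtrees that were removed, indexed by exit local time, form a Poisson process with intensity $\one_{[0,Z_r]}(u)\,\d u\otimes\N_r$.
\item[(F3)] \emph{Palm formulas} \cite{LG99,LG19}. Integrate a contour time against Lebesgue measure. The segment from the root to that point is a dressed Brownian path of Lebesgue-distributed duration. If one integrates against $L^r$ instead, it is a dressed Brownian path stopped at $r$.
\item[(F4)] \emph{Volume} \cite{CLG,ALG}. Let $\sigma_r$ be the duration of the snake truncated at $r\in[-\infty,a)$. Given $Z$, the expectation of $\e^{-\mu\sigma_r}$ is $\prod\varphi_\mu(\Delta)$, the product being over the jumps of $Z$ above $r$.
\end{itemize}

Let $W_{a,a'}$ be the measure on Brownian paths from $a$ to $a'$, that is, the integral over $t$ of the heat kernel times the law of the bridge of duration $t$. Let $W_a^r$ be the law of Brownian motion started from $a$ and stopped at $r$. The classical decomposition at the minimum reads
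\begin{equation}\label{eq:min}
W_{a,a'}=2\int_{-\infty}^{a\wedge a'}\d r\ W_a^r\otimes W_{a'}^r ,
\end{equation}
where the second path is reversed and appended to the first.

\subsection{Labelled graphs and Brownian surfaces}\label{sec:surfaces}

A \emph{scheme} of type $(g,k)$ is a map of genus $g$ with one face and $k$ numbered vertices of degree $1$, called marks, all other vertices having degree $3$. For $k\ge1$ and $(g,k)\ne(0,1)$, we define a measure $\Mb_{g,k}$ as follows. Sum over schemes, with a weight $2$ for each vertex of degree $3$. Integrate the labels of the vertices against Lebesgue measure. Put on each edge a dressed path distributed as $W_{a,a'}$, where $a,a'$ are the labels of its ends. We also set $\Mb_{0,1}=\int\d a\,\N_a$, the mark being the root.

We obtain a compact real graph $\Gamma$ with a continuous label function $h$. The contour of its face is a continuous surjection $p:\R/\sigma\mathbb Z\to\Gamma$, and we let $\vol$ be the image of Lebesgue measure. Points have at most three preimages, and branch points are dense on every arc.

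By (F3) and Mecke's formula, $\Mb_{g,k+1}=\Mb_{g,k}\otimes\vol$. Let $\Mb_g$ be $\sigma^{-1}\cdot\Mb_{g,1}$, with the mark forgotten. Since $\Mb_{g,2}$ is symmetric in its marks, we get
\begin{equation}\label{eq:marks}
\Mb_{g,k}=\Mb_g\otimes\vol^{\otimes k}.
\end{equation}
By invariance under translation of the labels, $\Mb_g$ is obtained by a Lebesgue-distributed shift from a measure $\M_g$ under which $\min h=0$.

Define $D^\circ$ on the contour circle by \eqref{eq:D0}, with $h\circ p$ in place of $h$. Let $D^*$ be the largest pseudo-distance on $\Gamma$ such that $D^*(p(s),p(t))\le D^\circ(s,t)$. Under $\M_g(\,\cdot\mid\sigma=1)$, the quotient of $(\Gamma,D^*,\vol)$ is \emph{the Brownian surface of genus $g$ with unit area}. It is the Gromov--Hausdorff--Prokhorov limit of uniform bipartite quadrangulations of genus $g$ with $n$ faces, distances being multiplied by $(9/8n)^{1/4}$ \cite{LG13,Mie13,BM22}.

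In \cite{BM22} the quotient is taken in two steps. Each edge of the scheme first gives a quadrilateral, and the quadrilaterals are then glued along their geodesic sides. The result is the same. Indeed, glued points are at $D^\circ$-distance $0$. Conversely, a path of length $D^\circ(s,t)$ in the glued space is obtained by following the running minima of the labels from $s$ and from $t$.

\begin{lemma}\label{lem:tg}
Under $\M_g$, the volume $\sigma$ is distributed as in \eqref{eq:arealaw}.
\end{lemma}

\begin{proof}
For $g=0$, use $\N_0(\sigma\in\d a)=(8\pi a^3)^{-1/2}\d a$ and $t_0=2/\sqrt\pi$. For $g\ge1$, the measure $\Mb_g$ is given by the recipe above with $k=0$, if we sum over rooted schemes and divide by $12g-6$. These schemes have $4g-2$ vertices and $6g-3$ edges. With the weight $\e^{-\mu\sigma}$, an edge has mass $\theta^{-1}\e^{-\theta|a-a'|}$, where $\theta=(32\mu)^{1/4}$. Therefore
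\[
\M_g[\e^{-\mu\sigma}]=\frac{2^{4g-2}}{12g-6}\,\theta^{6-10g}\,\Sigma_g,\qquad\Sigma_g=\sum\ \prod_{i=1}^{4g-3}\frac1{d_i}.
\]
The sum is over rooted schemes with a total order on their vertices, and $d_i$ counts the edges between the $i$ lowest vertices and the others. Chapuy, Marcus and Schaeffer \cite{CMS} showed that
\[
t_g=\frac{3^g\,2^{7-11g}}{(6g-3)\,\Gamma(\frac{5g-3}2)}\,\Sigma_g ,
\]
where $\Gamma$ is here Euler's function. It remains to invert the Laplace transform.
\end{proof}

\paragraph{Cycles at heights.} The connected components of $\{h>r\}$ in $\Gamma$ project onto those of the complement of the ball of radius $r$ in the surface. Indeed, $D^*(x,y)\ge h(x)+h(y)-2\max_\gamma\min_\gamma h$, the maximum being over paths from $x$ to $y$ in $\Gamma$, because the right-hand side is a pseudo-distance bounded by $D^\circ$. In positive genus a component may have several boundary cycles. We define them as its faces, in the following way.

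Call \emph{bottleneck} a point where $h$ reaches its minimum along some simple closed curve of $\Gamma$. There are finitely many of them. Let $\Gamma^r$ be $\Gamma$ cut open at the bottlenecks with label less than $r$. A \emph{cycle at height $r$} is a nonempty set made of all the contour times that lie on a given face of $\Gamma^r$ and visit a given component of $\{h>r\}$. As in \cite{LGR20}, its \emph{perimeter} is the limit of $\varepsilon^{-2}$ times the Lebesgue measure of those of its times that have label less than $r+\varepsilon$.

\subsection{The maximal spanning forest}

We work under $\Mb_{g,k}$. On each edge of the scheme, the label has a unique minimum, in the interior of the edge. These minima are distinct, and we use them as edge weights. Call \emph{cut point} a point where $h$ reaches its minimum along a simple closed curve, or along a simple path between two marks.

Identify all the marks and take the spanning tree of maximal weight. An edge lies outside this tree if and only if it is the lightest edge of some cycle. So the cut points are exactly the minima of the edges outside the tree. By Euler's formula, there are $m=2g+k-1$ of them. Cutting $\Gamma$ at these points leaves $k$ trees, each rooted at a mark.

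Call the marks \emph{good} if every bottleneck $q$ is joined to a mark by a path on which $h>h(q)$, except at $q$.

\begin{proposition}\label{prop:forest}
Take $k$ snakes under $\prod_i\d a_i\,\N_{a_i}$, and let $L^r$ be the sum of their exit local times at $r$. Take $m$ pairs of contour times $(s_j,s_j')$ under
\[
\one_{r_1>\dots>r_m}\prod_{j=1}^m\d r_j\,L^{r_j}(\d s_j)\,L^{r_j}(\d s_j'),
\]
and glue the two points of each pair. On the event that the resulting graph has one face, it is distributed as the restriction of $\Mb_{g,k}$ to good marks, and the glued points are its cut points.
\end{proposition}

\begin{proof}
Say that a set of edges of the scheme is \emph{admissible} if the following holds. Cutting these edges at their minima leaves $k$ trees with one mark each, and every cut end is strictly lower than the rest of the path that joins it to its mark.

We claim that an admissible set exists if and only if the marks are good, and that it is then unique. An edge of an admissible set is the lightest of a cycle once the marks are identified. So the set must be the complement of the maximal spanning tree. Bottlenecks are cut points, so the marks are good. Conversely, assume that the marks are good and let $q$ be a cut point. Both sides of $q$ are joined to marks by paths that stay above $h(q)$. This is clear if $q$ is the minimum of a path between marks. If $q$ is a bottleneck, it holds for one side, and hence for the other through the closed curve. Paths of the maximal spanning tree maximize the minimal weight, so the two paths from $q$ to the marks in the forest stay above $h(q)$ too. The claim is proved.

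We may therefore write the restricted measure as a sum over schemes and admissible sets, and apply \eqref{eq:min} to each cut edge. We obtain a sum over $k$ plane binary trees whose ends are paired, the result of the pairing having one face. Each branch point has weight $2$, and each unordered pair has weight $2\,\d r$. The edge leading to an end at level $r$ is distributed as $W_a^r$, and the other edges as $W_{a,a'}\,\d a'$. All edges are dressed. The only constraint is that the path from a mark to an end at level $r$ does not hit $r$ earlier.

The measure in the statement has the same description. To see this, add the $2m$ contour times one at a time. Since $L^r$ is diffuse, it does not charge the subtree spanned by the previous points. It is thus the sum of the exit local times of the snakes grafted on that subtree before the label hits $r$. By Mecke's formula and (F3), the new point adds a branch point of weight $2$, on either side, and a dressed edge stopped at $r$. The first point of each snake is given by (F3) alone. Finally, ordered pairs with weight $\d r$ amount to unordered pairs with weight $2\,\d r$.
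\end{proof}

\subsection{The skeleton of a Brownian surface}

Under $\Mb_g$, define the $\mu$-marks from a Poisson process with intensity $\vol\otimes\mathrm{Leb}_{\R_+}$. Say that $\mu$ is good if there is a $\mu$-mark and the $\mu$-marks are good. This property is increasing in $\mu$. It holds for $\mu$ large, because there are finitely many bottlenecks and $\vol$ has full support.

If $\mu$ is not good, set $\Sk_\mu=\dagger$. Otherwise, start from the $k$ trees of Proposition \ref{prop:forest}, each of which has one face, and perform the gluings in decreasing order of height. When two points are glued, the contour arriving at either of them continues from the other. So a gluing either joins two faces or divides one face in two. The faces that appear are the edges of a shape. Read upwards, a join is a split and a division is a merger. There are $g$ mergers, since one face is left at the end. We give the edge $f$ the path $r\mapsto L^r(f)$, and call the result $\Sk_\mu$.

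The nodes of $\Sk_\mu$ are the cut points. Each is visited exactly twice by the contour of $\Gamma$, and we call these two times its \emph{corners}.

\begin{proposition}\label{prop:bskel}
Under $\Mb_g$, on the event that $\mu$ is good, $\Sk_\mu$ is distributed as in Proposition \ref{prop:gfskel}.

Moreover, choose mothers as a function of the shape and the dates, so that $\Sk_\mu$ defines a pattern. Given $\Sk_\mu$, the contour order of the corners is distributed as the order of this pattern, with independent perturbations $B_e$ inserted on the inner edges. One can take for $\eta_{B_e}$ the sum of $\delta^2$ over the jumps inside $e$.
\end{proposition}

\begin{proof}
By \eqref{eq:marks}, we may work under the measure of Proposition \ref{prop:forest}, weighted by $\mu^k\e^{-\mu\sigma}/k!$. Fix the dates, the shape and the heights of the nodes, and forget the weight for the moment.

We give each face an origin. For an initial tree it is the root. A face created by a join inherits the origin of the mother. A face created by a division has its new corner as origin. The \emph{position} of a contour time on the face $f$ at height $r$ is the $L^r$-measure of the arc from the origin to that time, divided by $L^r(f)$.

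We treat the nodes from the top down. By (F1), a tip edge ending at height $s$ is distributed as $\sT_{s,x}\,\d x$. Consider a node at height $t$. By (F2), given what lies above, the subtrees hanging at height $t$ from the faces that end at this node form Poisson processes, with intensity length $\otimes\,\N_t$. There are two cases.
\begin{itemize}
\item A join of faces of lengths $x$ and $y$ has weight $2xy$. The positions $U,V$ of the glued points are independent and uniform.
\item A division of a face of length $z$ into lengths $x<z-x$ has weight $2z\,\d x$. The position $V$ at which the shorter arc starts is uniform.
\end{itemize}
Positions are transformed by rule (S) in the first case, and by rule (M) in the second. Rearranging arcs preserves length. So each new face, read from its origin, carries a Poisson process $(u_i,\omega_i)$ with intensity $\one_{[0,y]}\d u\otimes\N_t$, where $y$ is its length. Given the lengths, these processes are independent of each other, of $U$ and $V$, and of all that lies above.

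The length of such a face $e$ then evolves as $Q^{t,y}$. If $e$ ends at height $s$, we apply (F2) to the snakes $\omega_i$ at height $s$ and go on. Along $e$, a corner at position $u$ moves to
\[
B_e(u)=\sum_{u_i\le uy}Z_s(\omega_i)\Big/\sum_iZ_s(\omega_i),
\]
since almost surely no $u_i$ falls on a corner.

An inner edge thus contributes $y\,\sE_{s,x}^{t,y}\,\d x$, and the root edge contributes $y\,\sR^{t,y}$. At a join we collect $\d x\,\d y\cdot2xy\cdot(x+y)$. At a division we collect $\d z\cdot2z\,\d x\cdot x(z-x)$. Integrating over the heights and summing over the shapes gives $\Theta_{g,k}$.

We now restore the weight. We have $\sigma=\sum_e\sigma_e$, where $\sigma_e$ is the total duration of the snakes of the face $e$, truncated at its lower end. The weight therefore factorizes over the edges, and (F4) gives \eqref{eq:sklaw}. Given the skeleton, the variables $U,V$ are still uniform, and together with the maps $B_e$ they are still independent.

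Finally, fix $e$ and $u$. The snakes with $u_i\le uy$, and the others, give two independent CSBPs $Z'$ and $Z''$. By (F4), the expectation of $\e^{-\mu\sigma_e}$ given $(Z',Z'')$ is a function of $Z'+Z''$. So the weight does not change the law of $B_e(u)$ given the skeleton, and Lemma \ref{lem:ratio} applies.
\end{proof}

It remains to check that these skeletons fit together as $\mu$ varies.

\begin{lemma}\label{lem:consistent}
Let $\mu<\nu$, and assume that $\nu$ is good.
\begin{enumerate}
\item[(i)] For almost every $r>\min h$, the points of $\Sk_\nu$ at height $r$ are the cycles at height $r$ whose component contains a $\nu$-mark. Their sizes are the perimeters of these cycles.
\item[(ii)] The value $\mu$ is good if and only if there is a $\mu$-mark and every merger of $\Sk_\nu$ lies below one. In that case, $\Sk_\mu$ is obtained from $\Sk_\nu$ by erasing the points that lie below no $\mu$-mark.
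\end{enumerate}
\end{lemma}

\begin{proof}
(i) Consider the points of the forest whose path to the mark stays above $r$. By admissibility, this set contains both ends of every cut above $r$. Its image in $\Gamma$ is therefore the union of the components of $\{h>r\}$ that contain a mark. These components correspond to the connected components of the part of $\Sk_\nu$ above $r$.

The graph obtained by performing only the gluings above $r$ is $\Gamma^r$, cut at further points of label less than $r$. Every simple closed curve of $\Gamma^r$ stays above $r$, so each of these further cuts disconnects. Such a cut does not change how the times visiting a component of $\{h>r\}$ are grouped into faces. Also, each face alive at height $r$ visits a marked component, at a corner or at a mark. This identifies the faces with the cycles, and (F1) identifies sizes with perimeters.

(ii) The bottlenecks are the nodes $q$ whose two glued ends lie in the same component above $h(q)$. Either $q$ is a merger, or this component has at least two faces and so contains a merger. Hence, if there is a $\mu$-mark and every merger lies below one, then $\mu$ is good.

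Note that if no merger lies above a point of $\Sk_\nu$, then what lies above this point is a tree, and is a whole component. If some merger lies below no $\mu$-mark, this remark applied to the highest such merger shows that $\mu$ is not good. When $\mu$ is good, the same remark shows that a point lies below a $\mu$-mark if and only if its component contains one. Cut points for $\mu$ are cut points for $\nu$, so the last claim follows from (i).
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:slice}}\label{sec:proofslice}

The precise statement is that \emph{the sequence $(\Sk_\mu)_{\mu\ge1}$ has the same law under $\M_g$ and under $\n_g$.}

By Lemma \ref{lem:consistent}, $\Sk_\mu$ is the same function of $\Sk_\nu$ in the two models when $\mu<\nu$. By Propositions \ref{prop:gfskel} and \ref{prop:bskel}, the measures $\Mb_g$ and $\nb_g$ give the same $\sigma$-finite law to $\Sk_\nu$ on the event that $\nu$ is good. By the monotone class theorem, they give the same law to the whole sequence on the event that $\mu$ is good. These events increase to the whole space in both models. We then remove the shift, which is the height of the root.

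Each cycle at height $r$ belongs to $\Sk_\mu$ for $\mu$ large, since its component has positive volume. The same is true of each point of the diagram. By Lemma \ref{lem:consistent}(i), the perimeters at height $r$ can thus be read from the sequence for almost every $r>0$. By scaling, this holds almost everywhere for each fixed $r>0$. The last assertion of the theorem follows. \qed

\subsection{The cyclic order}

In the Brownian model, call \emph{node} a point that is a node of $\Sk_\mu$ for some $\mu$. The corners of the nodes are cyclically ordered by the contour.

\begin{proposition}\label{prop:joint}
The sequence $(\Sk_\mu)_{\mu\ge1}$ and the cyclic order of all corners have the same joint law under $\M_g$ and under $\n_g$.
\end{proposition}

\begin{proof}
We use the shifted measures. Fix $\mu$, and restrict them to an event of finite measure, determined by $\Sk_\mu$, on which $\mu$ is good. Let $O$ be the cyclic order of the corners of $\Sk_\mu$. For $\nu>\mu$, let $\pi_\nu$ be the law of the order that the pattern of $\Sk_\nu$ gives to these corners. By Lemma \ref{lem:mother}, it does not depend on the mothers, so it is a function of $\Sk_\nu$.

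In the diagram, the nodes of $\Sk_\mu$ lie in a closed set, which is made of nodes of $\Sk_\nu$ when $\nu$ is large. By Corollary \ref{cor:order}, the law of $O$ given the diagram and the marks is $\lim_\nu\pi_\nu$.

In the Brownian model, choose the mothers of $\Sk_\nu$ so that, at each split inside an edge of $\Sk_\mu$, the mother is the upper edge that belongs to $\Sk_\mu$. By Proposition \ref{prop:bskel}, given $\Sk_\nu$, the order $O$ is that of the pattern of $\Sk_\mu$ with maps inserted on its inner edges. The splits of $\Sk_\nu$ are main maps, and the $B_e$ are perturbations. Deleting the perturbations gives an order of law $\pi_\nu$.

In \eqref{eq:budget}, take for $H$ the sum of $\delta^2$ over the jumps inside the inner edges of $\Sk_\mu$, which is finite. Take for $\eta$ the part of this sum that comes from jumps which are not nodes of $\Sk_\nu$. Every jump eventually becomes a node: this holds in the diagram, hence also here by Theorem \ref{thm:slice}. So $\eta\to0$ as $\nu\to\infty$. By Proposition \ref{prop:stable}, the total variation distance between $\pi_\nu$ and the law of $O$ given $\Sk_\nu$ tends to $0$. By martingale convergence, the law of $O$ given the whole sequence is again $\lim_\nu\pi_\nu$.
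\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We show that, in the Brownian model, the nodes and their order determine the surface through the formulas of the introduction.

\begin{lemma}\label{lem:dense}
The following holds $\M_g$-almost everywhere. If $s\ne t$ and $p(s)=p(t)$, there are nodes whose two corners converge to $s$ and $t$. In particular, corners are dense in the contour circle.
\end{lemma}

\begin{proof}
We first show that every nontrivial arc of $\Gamma$ contains a node. We may assume that it avoids the vertices of the unmarked scheme. Labels along arcs are Brownian paths, hence nowhere monotone, and branch points are dense. So the arc contains two branch points $y,y'$ such that the minimum of $h$ between them is less than $h(y)\wedge h(y')$. Choose marks in the subtrees grafted at $y$ and $y'$, so close to these points that the minimum along the path between the marks is reached between $y$ and $y'$. This minimum is a cut point for all large $\mu$.

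Now let $x=p(s)=p(t)$. Near $x$ the graph is a tree, with two or three branches at $x$. So $s$ and $t$ are the visits of $x$ on the two sides of one branch. Take nodes converging to $x$ along an arc of that branch. Their two visits converge to $s$ and $t$. The last assertion follows, because the times that visit points with several preimages are dense.
\end{proof}

By density and continuity, the infima in \eqref{eq:D0} are the same over corners as over contour times. Thus $D\ge D^*$ on nodes. Conversely, $D^*(v,v')$ is the infimum of $\sum_iD^\circ(s_i,t_i)$ over finite chains from $v$ to $v'$ such that $p(t_i)=p(s_{i+1})$. By Lemma \ref{lem:dense}, each pair $(t_i,s_{i+1})$ is a limit of pairs of corners, equal or not, of a single node. Since $D^\circ$ is continuous, we get $D\le D^*$. Nodes are dense in the surface, which is compact. So their completion for $D$ is the Brownian surface.

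Consider now a mark $x$. Under $\N_a$, the component of the root in $\{h\ge a\}$ is reduced to the root. So the closure of the component of $x$ in $\{h>r\}$ shrinks to $x$ as $r\uparrow h(x)$. A node at height $r$ on the tip edge of $x$ belongs to this closure. Hence the nodes met on the way to $x$ converge to $x$. Moreover, $\mu^{-1}$ times the counting measure of the $\mu$-marks converges weakly to $\vol$.

By Proposition \ref{prop:joint}, the same statements hold in the diagram. There the marks are Poisson with intensity $\A$, and independent of the uniform variables. So the nodes converge along $\A$-almost every leaf, and the rescaled counting measures converge to $\mathrm{Vol}$. We conclude that $(\mathbf S,D,\mathrm{Vol})$ under $\n_g$ has the law of the quotient of $(\Gamma,D^*,\vol)$ under $\M_g$. In particular $A$ is distributed as $\sigma$. Lemma \ref{lem:tg} and Brownian scaling complete the proof. \qed

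\subsection{The Brownian disk}

We use Le Gall's construction of the disk \cite{LG19}, in its pointed form (see also \cite{LGR21}). Take a snake under $\int_0^\infty\d a\,\N_a$, condition it on $Z_0=x$, and truncate it at $0$. On the points with positive label, define $D^*$ as before from the truncated contour, setting $D^\circ=\infty$ when the maximum in \eqref{eq:D0} is $0$. The completion of the quotient is the free Brownian disk with perimeter $x$, biased by its volume.

\begin{proof}[Proof of Corollary \ref{cor:disk}]
The measure $\Mb_{0,1}$ is $\sigma\cdot\Mb_0$, rooted at the first mark. Consider the cycle at height $0$ below this mark, on the event that there is one. The truncated snake consists of the component above this cycle, together with its boundary. Lemma \ref{lem:dense} applies inside the component, and the modified function $D^\circ$ is continuous on the open set where it is finite. As in the previous section, the nodes above the cycle and their order therefore give back the biased disk, with its volume measure.

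We transfer this to $A\cdot\nb_0$ by Proposition \ref{prop:joint}. By \eqref{eq:spine}, given that the cycle has size $x$, the tree above it has the law $\P_x$ biased by $A$. As there are no mergers, the order of its corners is already fixed when they reach that cycle. By Lemma \ref{lem:mother} and Corollary \ref{cor:order}, the law of this order does not depend on the choice of mothers, so it is the order built under $\P_x$. Removing the bias on both sides proves the result for almost every $x$, and then for every $x$ by scaling.
\end{proof}

\subsection{Two remarks}

The constant in \eqref{eq:K} can be checked directly on the torus. Set $b=\sqrt{\mu/2}$ and $\theta=\sqrt{8b}$. Weighting $Z$ by $\prod\varphi_\mu(\Delta)$ turns its mechanism into $\sqrt{8/3}\,(\lambda-b)\sqrt{\lambda+2b}$, which vanishes at $b$ with derivative $\theta$. The part of the diagram below the merger has one split and two parallel edges. Computing as in Proposition \ref{prop:gfskel}, we find
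\[
\n_1[\e^{-\mu A}]=\frac1{2\theta}\iint xy\,\e^{-b(x+y)}\,w(x+y)\,\varphi_\mu(x+y)\,\d x\,\d y=\frac1{72\mu},
\]
which agrees with \eqref{eq:arealaw} and the known value $t_1=1/24$.

Finally, our results concern the continuum. We have not proved that the discrete cycles of triangulations of positive genus converge to the diagram. The construction also makes sense when started from several cells of positive sizes. We expect that it then gives the Brownian surfaces with boundary of \cite{BM22}, but we have proved this only for the disk.

\end{document}
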